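\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{abstract}
The intrinsic volumes $V_k$ of a closed Riemannian $n$-manifold are the total masses of its Lipschitz--Killing curvature measures. Alesker and Petrunin conjectured that they are bounded in terms of the dimension, the diameter and a lower bound on the sectional curvature, and predicted their limits under collapse. Boundedness is known for the volume, the total scalar curvature and the Euler characteristic.

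We prove the boundedness conjecture for $V_{n-4}$, which settles it in all dimensions $n\leq 6$. Under a lower bound on the curvature operator, we prove it for all $k$ and $n$. No lower bound on the volume is assumed. In the same cases, we show that if the manifolds collapse to a smooth manifold $B$ with fibre $F$, then their curvature measures converge to $\chi(F)$ times those of $B$.
\end{abstract}

\title{Intrinsic Volumes and Curvature Measures of Collapsing Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Background}
Federer's curvature measures \cite{Federer} localise the intrinsic volumes of convex bodies and of submanifolds of Euclidean space. They belong to a larger family of tensor-valued curvature measures, which contains the singular curvature tensors of Bernig \cite{Bernig} and whose smooth covariant members were classified by Saienko \cite{Saienko}. By Weyl's theorem \cite{Weyl}, the curvature measures of a closed $n$-dimensional submanifold $M$ depend only on its metric $g$. They vanish if $n-k$ is odd, and for $k=n-2j$ they are
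\begin{equation}\label{eq:LK}
\Phi_k(M,U)=\frac{1}{(2\pi)^j\,j!\,k!}\int_U[R^jg^k]\,d\vol,\qquad V_k(M)=\Phi_k(M,M).
\end{equation}
Here $R^j$ is the $j$-th exterior power of the curvature tensor and the bracket is the complete contraction, see Section \ref{sec:forms}. Thus $V_n$ is the volume, $V_{n-2}$ is a multiple of the total scalar curvature, and $V_0=\chi$. Bernig's tensors arise from partial contractions of $R^j$.

On convex bodies, the intrinsic volumes are locally bounded and continuous. The intrinsic counterpart of convexity is a lower bound on the sectional curvature, and one may ask what remains of these properties. In joint work with Petrunin, Alesker \cite[Sections 3 and 4]{Alesker18} proposed a conjectural answer, which includes the following two statements.
\begin{itemize}
\item[(A)] If $M$ is closed and connected with $\sec\geq-1$ and diameter at most $D$, then $|V_k(M)|\leq C(n,D)$ for all $k$.
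\item[(B)] If such manifolds $M_l$ converge in the Gromov--Hausdorff sense to a closed Riemannian manifold $B$, then $V_k(M_l)-\chi(F_l)V_k(B)\to0$.
\end{itemize}
In (B), $F_l$ is the fibre of the fibration $M_l\to B$ which exists for large $l$ by Yamaguchi's theorem \cite{Yamaguchi}.

Statement (A) is Bishop's inequality for $k=n$ and follows from Gromov's Betti number theorem \cite{Gromov} for $k=0$. The case $k=n-2$ is a theorem of Petrunin \cite{Petrunin}, recently extended to certain singular manifolds by Li \cite{Li}. Lebedeva and Petrunin \cite{LP} proved the convergence of $V_{n-2}$ in the absence of collapse. For collapsing sequences, Fujioka \cite{Fujioka} treated $k=0$, and Alesker \cite{Alesker21} verified (B) for a fixed Riemannian submersion whose fibres are scaled down.

The present paper proves (A) and (B) for $k=n-4$ and, under a lower bound on the curvature operator, for all $k$. The sign information we need is classical \cite{Chern55,Kulkarni,Thorpe}. It has lately been used for sharp bounds on the scalar curvature by Ge, Li and Li \cite{GLL} and by Xu \cite{Xu}.

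From \cite{Petrunin,LP} we take the idea of combining a Bochner formula with the Gauss--Bonnet theorem on level sets of distance functions. From Perelman \cite{Perelman} we take the control of their Hessians by a single semi-convex function $w$. For $j\geq2$, the error terms are products of curvatures and Hessians of the same order as the quantity to be estimated. The new step is to pass to the graph of a large multiple of $w$. By the Gauss equation, the curvature of the graph dominates these errors with a large factor, so that they can be absorbed.

Section \ref{sec:forms} contains the algebra of double forms and two integral formulae. In Section \ref{sec:comparison} we construct the auxiliary functions and maps. The results stated in Subsection \ref{sec:results} are proven in Section \ref{sec:proofs}.

\subsection{Main Results}\label{sec:results}
In the algebra of double forms, $\frac12g^2$ is the curvature tensor of the unit sphere. We put $K:=R+\frac12g^2$ throughout.

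\begin{Def}
A double form $\omega$ of bi-degree $(p,p)$ is \emph{positive} if $\omega(\sigma;\sigma)\geq0$ for all decomposable $p$-vectors $\sigma$. A curvature tensor is \emph{$j$-positive} if its first $j$ powers are positive. For $1\leq j\leq n/2$, let $\MM^n_j$ be the class of complete connected $n$-manifolds on which $K$ is $j$-positive.
\end{Def}

The class $\MM^n_1$ is defined by $\sec\geq-1$, and $\MM^n_2=\MM^n_1$ for $n\geq4$. A manifold with curvature operator $\geq-1$ lies in every $\MM_j^n$ (Lemma \ref{lem:examples}).

\begin{Thm}\label{thm:bound}
There is a constant $C(n)$ such that, for all $M\in\MM^n_j$, $p\in M$ and $0<r\leq1$,
$$\int_{B(p,r)}|R^j|\,d\vol\leq C(n)\,r^{n-2j}.$$
\end{Thm}

The case $j=1$ is Petrunin's theorem. Since the full norm of $R^j$ is estimated, the bound applies to all its contractions, and hence to the tensor-valued curvature measures as well.

\begin{Cor}\label{cor:A}
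Statement \emph{(A)} holds for $k=n-4$ in every dimension, and for all $k$ if $n\leq6$. It holds for all $k$ and $n$ if the curvature operator is at least $-1$. In each of these cases, $V_k(M_l)\to0$ whenever $M_l$ converges to an Alexandrov space of dimension less than $k$.
\end{Cor}

Next, we determine the limit when the manifolds collapse to a smooth base.

\begin{Thm}\label{thm:collapse}
Let closed manifolds $M_l\in\MM^n_j$ converge to a closed Riemannian manifold $B$ of dimension $m\leq n$. Let $\pi_l:M_l\to B$ be Yamaguchi's fibrations, with fibres $F_l$, and let $k=n-2j$. Then, for every $h\in C^\infty(B)$,
$$\int_{M_l}h\circ\pi_l\;d\Phi_k(M_l,\cdot)-\chi(F_l)\int_Bh\;d\Phi_k(B,\cdot)\longrightarrow0,$$
where $\Phi_k(B,\cdot)=0$ for $k>m$. In particular, \emph{(B)} holds in all the cases listed in Corollary \ref{cor:A}.
\end{Thm}

These results fall short of the full conjectures of \cite{Alesker18} in two respects. First, Theorem \ref{thm:collapse} does not cover singular limit spaces. Second, if only the sectional curvature is bounded below, we obtain nothing for $1\leq k\leq n-6$. The reason is that non-negative sectional curvature does not imply $3$-positivity, by Geroch's example \cite{Geroch}.

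\section{Double Forms}\label{sec:forms}

Let $(V,g)$ be a Euclidean space of dimension $n$. A \emph{double form} of bi-degree $(p,q)$ is an element of $\bigwedge^pV^*\otimes\bigwedge^qV^*$, and the product is $(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta')$. Double forms with $p=q$ commute with each other. Bilinear forms have bi-degree $(1,1)$. Curvature tensors have bi-degree $(2,2)$, with the sign for which $R(x,y;x,y)$ is the sectional curvature of an orthonormal pair. If $\omega$ has bi-degree $(n,n)$, we write $[\omega]:=\omega(e;e)$, where $e$ is a unit $n$-vector. Unless stated otherwise, $C$ denotes a constant depending only on $n$.

If $\omega$ has bi-degree $(p,p)$ and $\xi_1,\ldots,\xi_{n-p}$ are independent covectors, then
\begin{equation}\label{eq:slice}
[\omega\,(\xi_1\otimes\xi_1)\cdots(\xi_{n-p}\otimes\xi_{n-p})]=|\xi_1\wedge\dots\wedge\xi_{n-p}|^2\,\omega(\sigma;\sigma),
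\end{equation}
where $\sigma$ is a unit $p$-vector of their common kernel. By diagonalisation, the product of a positive double form with a positive semi-definite bilinear form is therefore positive. We say that $S$ \emph{dominates} a symmetric bilinear form $A$ if $-S\leq A\leq S$.

\begin{Lemma}\label{lem:dom}
Let $P$ be a $j$-positive curvature tensor, $a\leq j$ and $2a+b\leq n$. If $S_i$ dominates $A_i$ for $i=1,\ldots,b$, then $P^a(S_1\cdots S_b\pm A_1\cdots A_b)$ is positive and
$$|P^aA_1\cdots A_b|\leq C\,[P^aS_1\cdots S_b\,g^{n-2a-b}].$$
Furthermore, $P+S^2$ is $j$-positive for every $S\geq0$.
\end{Lemma}
\begin{proof}
Write $A_i=A_i^+-A_i^-$ and $S_i=A_i^++A_i^-$ with $A_i^\pm\geq0$. Expanding the products gives the first claim, and the last one follows from the binomial formula. The double form $P^aA_1\cdots A_b$ is symmetric and satisfies the first Bianchi identity. Such a form is determined by its values $\omega(\sigma;\sigma)$ on decomposable unit vectors \cite{Thorpe,Kulkarni}, so their maximum modulus is a norm on this finite-dimensional space. These values are bounded by those of $P^aS_1\cdots S_b$, and the latter by the right-hand side, in view of \eqref{eq:slice}.
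\end{proof}

\begin{Lemma}\label{lem:examples}
A curvature tensor $P$ with non-negative sectional curvature is $2$-positive. If $P$ is positive semi-definite on $\bigwedge^2V$, it is $j$-positive for all $j$.
\end{Lemma}
\begin{proof}
The value of $P^2$ on a $4$-plane is a positive multiple of the Gauss--Bonnet integrand of the restriction of $P$ to this plane. It is non-negative by the theorem of Chern and Milnor \cite{Chern55}. In the second case, $P=\sum\alpha_i\otimes\alpha_i$ with $2$-forms $\alpha_i$, so each power of $P$ is a sum of terms $\beta\otimes\beta$.
\end{proof}

On a Riemannian manifold, let $D=\sum_c(e^c\otimes1)\nabla_{e_c}$ be the covariant exterior derivative. It is an antiderivation with respect to the first degree, and $Dg=DR=0$. If $\omega$ has bi-degree $(n-1,n)$ and compact support, then $\int[D\omega]=0$ by the divergence theorem. Integrals are always taken with respect to the Riemannian volume.

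Given a smooth function $f$, put $v:=1\otimes df$ and $F:=Dv=\nabla^2f$, and let $\iota$ be the contraction with $\nabla f$ in the second factor. The second formula below reduces to Bochner's for $i=1$. Identities of this kind go back to Chern \cite{Chern45} and Reilly \cite{Reilly}.

\begin{Lemma}\label{lem:identities}
Let $\Theta$ be a smooth compactly supported double form of bi-degree $(p,p)$. Then
\begin{align}
\int[R^iF\,\Theta]&=-\int[R^iv\,D\Theta]&&\text{if }p=n-2i-1,\label{eq:div}\\
\int\big[R^i\big(|\nabla f|^2\Theta-v\,\iota\Theta\big)\big]&=i\int\big[R^{i-1}\big(F^2\Theta-vF\,D\Theta\big)\big]&&\text{if }p=n-2i,\ i\geq1.\label{eq:Bochner}
\end{align}
\end{Lemma}
\begin{proof}
Integrating $D(vR^i\Theta)$ gives \eqref{eq:div}. If $\omega$ has bi-degree $(n,n)$, then $v\omega=0$, and applying $\iota$ yields $|\nabla f|^2\omega=v\,\iota\omega$. The Ricci identity reads $DF=-\iota R$. For $\omega=R^i\Theta$ we obtain
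$$R^i\big(|\nabla f|^2\Theta-v\,\iota\Theta\big)=-i\,v\,DF\,R^{i-1}\Theta.$$
Now \eqref{eq:Bochner} follows by integrating
$D(vFR^{i-1}\Theta)=R^{i-1}\big(F^2\Theta+v\,DF\,\Theta-vF\,D\Theta\big)$.
\end{proof}

We need two instances of the Gauss equation. The metric $\hat g=g+d\psi\otimes d\psi$ of the graph of a function $\psi$ satisfies
\begin{equation}\label{eq:graph}
\hat R=R+\frac{(\nabla^2\psi)^2}{2W},\qquad\hat\nabla^2f=\nabla^2f-\frac{\langle\nabla f,\nabla\psi\rangle}{W}\nabla^2\psi,\qquad W:=1+|\nabla\psi|^2.
\end{equation}
If $N$ is a regular level set of $(f_1,\ldots,f_k)$ and $(G^{ab})$ is the inverse of the Gram matrix of the $\nabla f_a$, then
\begin{equation}\label{eq:Gauss}
R_N=R+\tfrac12\sum_{a,b}G^{ab}\,\nabla^2f_a\,\nabla^2f_b\qquad\text{on }TN.
\end{equation}

\section{Comparison Geometry}\label{sec:comparison}

Besides the comparison theorems of Bishop and Toponogov and Gromov's compactness theorem, we use the following facts. They concern complete $n$-manifolds with $\sec\geq-1$ and their limits.
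\begin{itemize}
\item[(F1)] In a finite-dimensional Alexandrov space, the points whose tangent cone does not split off $\R^k$ form a set of Hausdorff dimension at most $k-1$, for $k\geq1$ \cite[\S10]{BGP}.
\item[(F2)] The rank of $H_*(B(p,3);\mathbb{Q})\to H_*(B(p,15);\mathbb{Q})$ is at most $C$ \cite{Gromov}.
\item[(F3)] On a compact set, Riemannian convolution approximates a $\lambda$-concave function uniformly by smooth functions with Hessian at most $(\lambda+o(1))g$. Their gradients accumulate only in the superdifferential of the given function \cite{GW,GS}.
\end{itemize}
We write $d_p$ for the distance from $p$.

\begin{Lemma}\label{lem:strainer}
For every $\eta>0$ there is $\delta=\delta(n,\eta)\in(0,1)$ with the following property. Suppose that $\sec\geq-\delta$ and that $(M,p)$ is $\delta$-close in the pointed Gromov--Hausdorff sense to $(\R^k\times Y,0)$, where $Y$ is a non-negatively curved cone, possibly a point. Then there are smooth functions $f=(f_1,\ldots,f_k)$, $w$ and $y$ on $B(p,100)$ such that:
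\begin{itemize}
\item[(a)] $f(p)=0$ and $|\langle\nabla f_a,\nabla f_b\rangle-\delta_{ab}|\leq\eta$;
\item[(b)] $|\nabla w|\leq\eta$, and $\nabla^2w+g$ is non-negative and dominates each $\nabla^2f_a$;
\item[(c)] $|y-\frac12d_p^2|\leq\eta$, $|\nabla y|\leq d_p+1$ and $\nabla^2y\leq2g$;
\item[(d)] where $d_p\geq1$ and $|f|\leq\frac12$, the distance from $\nabla y$ to the span of the $\nabla f_a$ is at least $\frac12$.
\end{itemize}
\end{Lemma}
\begin{proof}
By compactness, it suffices to construct the functions for large $l$ along a sequence $(M_l,p_l)\to(\R^k\times Y,0)$ with $\sec\geq-o(1)$. Fix a large $T$, and let $d_a^\pm$ be the distances from points of $M_l$ converging to $\pm Te_a\in\R^k\times\{0\}$.

In the limit space, every geodesic issuing from $\R^k\times\{0\}$ extends to a ray. Angles are lower semi-continuous, and the three angles between three directions add up to at most $2\pi$. Applying this to a geodesic, its extension and a second geodesic, we see that the angles between directions to $p_l$ and to the chosen points converge, for any choice of minimising geodesics. So the inner products of supergradients of the $d_a^\pm$ and of $\frac12d_{p_l}^2$ converge uniformly to their values in the limit. There, $\nabla d_a^\mp=\pm e_a+O(1/T)$, and the gradient of $\frac12d_0^2$ at $(z,c)$ has the components $z$ and $c$.

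Smooth all these functions by (F3), keeping their names, and call the last one $y$. Put $f_a=d_a^--d_a^-(p_l)$ and $w=-\sum_a(d_a^++d_a^-)$. For $T$ and then $l$ large, (a), (c), (d) and the bound on $\nabla w$ hold. With $\lambda=3/T$, the forms $P_a^\pm=\lambda g-\nabla^2d_a^\pm$ are non-negative and add up to $\nabla^2w+2k\lambda g$. Since $\nabla^2f_a=\lambda g-P_a^-$, we obtain (b) once $(2k+1)\lambda\leq1$.
\end{proof}

\begin{Lemma}\label{lem:Betti}
If $\eta$ is small in terms of $n$, then for $|z|\leq\frac12$ and $1\leq t\leq2$ the set $N(z,t):=\{f=z,\ y\leq t\}$ is a compact manifold with boundary in $B(p,3)$, and $|\chi(N(z,t))|\leq C$.
\end{Lemma}
\begin{proof}
By (d), $y$ has no critical points on the compact set $\{f=z,\ 1\leq y\leq4000\}$. Hence $N(z,t)$ is a manifold with boundary and a retract of $\{f=z,\ y\leq4000\}$. For $x\in B(p,15)$, lift the segment from $f(x)$ to $z$ to a curve which starts at $x$ and is orthogonal to the level sets of $f$. By (a), this curve stays in $B(p,80)$. Taking its endpoint and then retracting, we obtain a retraction of $B(p,15)$ onto $N(z,t)$. So the identity of $H_*(N(z,t))$ factors through the map in (F2).
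\end{proof}

For the rest of this section, let $M_l\to B$ be as in Theorem \ref{thm:collapse}, with $m\geq1$. We regard $B$ as isometrically embedded in some $\R^N$ and often drop the index $l$. A \emph{semi-concave lift} of a smooth function $z$ on an open subset of $B$ is a sequence of smooth functions $f_l$ with $f_l-z\circ\pi_l\to0$ and $\nabla^2f_l\leq\lambda g$ for a fixed $\lambda$. A sequence of maps $u_l:M_l\to B$ is \emph{admissible} if its uniform distance from $\pi_l$ tends to zero and it is locally a fixed smooth function of finitely many semi-concave lifts. We put
$$\bar g:=g-u^*g_B,\qquad E:=\nabla du.$$

\begin{Lemma}\label{lem:lifts}
If $u_l$ is admissible, then $du\,du^*\to\mathrm{id}$ uniformly. Any two admissible sequences are asymptotic in $C^1$. For large $l$, $u_l$ is a fibre bundle whose fibre has Euler characteristic $\chi(F_l)$.
\end{Lemma}
\begin{proof}
Let $f_l$ be a semi-concave lift of $z$, and let $x_l\to x$. Semi-concavity along a geodesic from $x_l$ to a point near $\exp_x(s\nabla z/|\nabla z|)$ gives $\liminf|\nabla f_l(x_l)|\geq|\nabla z(x)|-O(s)$. Along the geodesic of length $s$ in the direction $-\nabla f_l$, it gives $\limsup|\nabla f_l(x_l)|\leq|\nabla z(x)|+O(s)$. So the norms of the gradients converge. Sums of semi-concave lifts are semi-concave lifts, so the inner products of gradients converge as well. By the chain rule, the same holds for functions $z\circ u_l$ and $z'\circ u_l'$, where $u_l$ and $u_l'$ are admissible. This yields the first two claims. Finally, $u_l$ is a proper submersion homotopic to $\pi_l$, so their fibres are homotopy equivalent.
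\end{proof}

In particular, $\bar g$ differs by $o(1)$ from the restriction of $g$ to the fibres, extended by zero on their orthogonal complements. The following lemma says that $E$ can be made small, up to a Hessian and a vertical term.

\begin{Lemma}\label{lem:maps}
For every $\eta>0$ there are admissible maps $u_l$, functions $w_l\to0$ in $C^1$ and a constant $C_\eta$ such that, for large $l$ and all unit vectors $\xi$ tangent to $B$, the form $\langle E,\xi\rangle$ is dominated by $\nabla^2w+\eta g+C_\eta\bar g$.
\end{Lemma}
\begin{proof}
Here $C$ may depend on $B$. Fix a small $t>0$, a point $x_\alpha\in B$ and an orthonormal basis $e_a$ at $x_\alpha$. Let $s_{\pm a}$ be half the squared distance from $\exp(\pm te_a)$. On $B(x_\alpha,t)$ we have $\nabla^2s_q=g_B+O(t^2)$ for $q=\pm1,\ldots,\pm m$. So $z^a=(s_{-a}-s_a)/2t$ are coordinates with $\nabla z^a(x_\alpha)=e_a$ and $\nabla^2z^a=O(t)$.

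By (F3) and Hessian comparison, the $s_q$ have semi-concave lifts $\tilde s_q$ with $P_q:=(1+Ct^2)g-\nabla^2\tilde s_q\geq0$. Put
$$f^a=\frac{\tilde s_{-a}-\tilde s_a}{2t},\qquad u_\alpha=z^{-1}\circ f,\qquad w_\alpha=\frac1t\sum_q(s_q\circ u_\alpha-\tilde s_q),\qquad P_\alpha=\frac1t\sum_qP_q.$$
We have $w_\alpha\to0$ in $C^1$ by the proof of Lemma \ref{lem:lifts}. Let $E_\alpha=\nabla du_\alpha$. Since $dz^a(E_\alpha)=\nabla^2f^a-u_\alpha^*\nabla^2z^a$ and $\nabla^2f^a=(P_a-P_{-a})/2t$, the components of $E_\alpha$ are dominated by $C(P_\alpha+tg)$. With $\rho=t^{-1}\sum_qs_q$,
$$\nabla^2w_\alpha=P_\alpha-\frac{2m}{t}(g-u_\alpha^*g_B)+d\rho(E_\alpha)+O(t).$$
Now $d\rho(x_\alpha)=0$ and $\nabla^2\rho=O(1/t)$. So there is $c>0$, independent of $t$, such that over $B(x_\alpha,3ct)$
\begin{equation}\label{eq:local}
\nabla^2w_\alpha\geq\tfrac12P_\alpha-\frac{2m}{t}(g-u_\alpha^*g_B)-Ct\,g.
\end{equation}

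Let the $x_\alpha$ form a maximal $ct$-separated set, so that the balls $B(x_\alpha,3ct)$ have multiplicity at most $C$. Take a partition of unity $\zeta_\alpha$ subordinate to the balls $B(x_\alpha,2ct)$. Take also cut-offs $\zeta_\alpha'$ supported in $B(x_\alpha,3ct)$ and equal to $1$ near the support of $\zeta_\alpha$. Put $\lambda_\alpha=\zeta_\alpha(u_\alpha)/\sum_\beta\zeta_\beta(u_\beta)$. Let $u$ be the nearest point projection of $\sum\lambda_\alpha u_\alpha\in\R^N$ to $B$, and let $w=\sum\zeta'_\alpha(u)w_\alpha$. Then $u$ is admissible and $w\to0$ in $C^1$.

Let $P$ be the sum of those $P_\alpha$ for which $\zeta_\alpha'(u)=1$ at the given point. We have $u_\alpha-u_\beta\to0$ in $C^1$ and $\sum\lambda_\alpha=1$. Hence the terms of $E$ which involve derivatives of the $\lambda_\alpha$ are dominated by $o(1)(g+P)$. The Hessian of the projection is normal to $B$ on tangent vectors. It follows that the components of $E$ are dominated by $C(P+tg)$ for large $l$.

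Likewise, the terms of $\nabla^2w$ which involve derivatives of $\zeta_\alpha'(u)$ are dominated by $o(1)(g+P)$. Since $g-u_\alpha^*g_B=\bar g+o(1)$ and $\bar g\geq-o(1)g$, summing \eqref{eq:local} gives $\nabla^2w\geq\frac14P-(C/t)\bar g-Ct\,g$. It remains to multiply $w$ by a constant and to choose $t$ small in terms of $\eta$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Boundedness}
The induction requires a statement about mixed products of curvatures and Hessians. Let $M\in\MM^n_j$ and $0\leq d\leq2j$. For a field $H\geq0$ of symmetric forms, put
$$D_d(H):=\sum_{2a+b=d}[K^aH^bg^{n-d}]\geq0,\qquad D_{\leq d}(H):=\sum_{d'\leq d}D_{d'}(H).$$
We say that a product $K^aA_1\cdots A_b$ has \emph{order} $2a+b$; additional bounded factors do not count towards the order. If the $A_i$ are dominated by a multiple of $H+g$, then by Lemma \ref{lem:dom} a product of order $d$ is $O(D_{\leq d}(H))$.

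\begin{Prop}\label{prop:main}
Let $M\in\MM^n_j$ and $0\leq d\leq2j$. If $\varphi$ is smooth on $B(p,2)$ with $|\nabla\varphi|\leq1$ and $\nabla^2\varphi+g\geq0$, then
$$\int_{B(p,1)}D_d(\nabla^2\varphi+g)\leq C.$$
\end{Prop}

Let us record how this statement scales. For $r\leq1$, replace $g$ by $r^{-2}g$ and $\varphi$ by $\varphi/r$. Then $K$ becomes $r^{-2}K$ plus a non-negative multiple of $g^2$, and $\nabla^2\varphi+g$ becomes at least $r^{-1}$ times itself. By Lemma \ref{lem:dom}, the hypotheses are preserved, and
\begin{equation}\label{eq:scaling}
\text{the new measure }D_d\,d\vol\text{ is at least }r^{d-n}\text{ times the old one.}
\end{equation}
Dividing $\varphi$ by a constant and covering by small balls, we see that the proposition for a given $d$ implies a more general bound. Namely, if $|\nabla\varphi|\leq L$ and $H=\nabla^2\varphi+\lambda g\geq0$ on $B(p,r')$, and $r<r'$, then $\int_{B(p,r)}D_d(H)\leq C(n,L,\lambda,r,r')$. We use this without further mention.

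The main step is the following local estimate.

\begin{Lemma}\label{lem:local}
Let $1\leq i\leq j$ and $k=n-2i$, and assume Proposition \ref{prop:main} for all $d<2i$. There is $\delta=\delta(n)>0$ such that, if $M\in\MM^n_j$ satisfies the hypotheses of Lemma \ref{lem:strainer} with these $k$ and $\delta$, then
$$\int_{B(p,1/5)}D_{2i}(\nabla^2\varphi+g)\leq C$$
for every smooth $\varphi$ on $B(p,4)$ with $|\nabla\varphi|\leq1$ and $\nabla^2\varphi+g\geq0$.
\end{Lemma}
\begin{proof}
Let $\varepsilon>0$ be small, to be fixed at the end. The constant $C$ does not depend on $\varepsilon$, whereas $C_\varepsilon$ and the constants in $O(\cdot)$ may. Take $f,w,y$ from Lemma \ref{lem:strainer} with $\eta=\varepsilon^2$, and put
$$\psi=\varepsilon\varphi+\varepsilon^{-1}w,\qquad H=\varepsilon(\nabla^2\varphi+g)+\varepsilon^{-1}(\nabla^2w+g)=\nabla^2\psi+\lambda g,\qquad\lambda=\varepsilon+\varepsilon^{-1}.$$
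Then $|\nabla\psi|\leq2\varepsilon$, and $\varepsilon H$ dominates each $\nabla^2f_a$. The terms of lower order will be bounded by
$$\LL:=D_{\leq2i-1}(H+2g-\nabla^2y).$$
By the assumption, applied to $\psi-y$, we have $\int_{B(p,3)}\LL\leq C_\varepsilon$.

From now on, brackets, norms and integrals refer to the graph metric $\hat g=g+d\psi\otimes d\psi$. It is within a factor $1+4\varepsilon^2$ of $g$. The Gram matrix of the $df_a$ differs from the identity by at most $C\varepsilon^2$. Put
$$P:=K+\frac{H^2}{2W},\qquad T:=[P^i\hat g^k],\qquad F_a:=\hat\nabla^2f_a.$$
The tensor $P$ is $j$-positive, so $|P^i|\leq CT$. By \eqref{eq:graph}, $\hat R-P$ has order at most one, and $F_a$ is dominated by $5\varepsilon H+8g$. Moreover, $[P^{i-s}H^{2s}\hat g^k]\leq(2W)^sT$ for $1\leq s\leq i$. Lemma \ref{lem:dom} now gives
\begin{equation}\label{eq:absorb}
\hat R^i=P^i+O(\LL),\qquad|\hat R^{i-s}F_{a_1}\cdots F_{a_{2s}}|\leq C\varepsilon^2T+O(\LL)\quad(1\leq s\leq i).
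\end{equation}

Let $\zeta=\alpha(f)\beta(y)$. Here $\alpha\geq0$ is a smooth function supported in $\{|z|<\frac12\}$ and equal to $1$ for $|z|\leq\frac14$, and $\beta$ decreases smoothly from $1$ on $(-\infty,1]$ to $0$ on $[2,\infty)$. Then $\zeta$ has compact support in $B(p,3)$ and equals $1$ on $B(p,1/5)$. Let $\tau$ be the part of $\hat g$ orthogonal to the level sets of $f$. Thus $0\leq\tau\leq\hat g$, and $\sum df_a\otimes df_a$ differs from $\tau$ by at most $C\varepsilon^2$.

\emph{Step 1: reduction to the level sets.} Suppose that $k\geq1$. Formula \eqref{eq:Bochner} for $f_a$ and $\Theta=\zeta\hat g^k$ reads
$$\int\zeta\big[\hat R^i\big(|df_a|^2\hat g^k-k(df_a\otimes df_a)\hat g^{k-1}\big)\big]=i\int\zeta[\hat R^{i-1}F_a^2\hat g^k]+i\int[\hat R^{i-1}F_a(d\zeta\otimes df_a)\hat g^k].$$
The last integrand has order $2i-1$. Summing over $a$ and using \eqref{eq:absorb}, we obtain
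$$k\int\zeta[P^i(\hat g-\tau)\hat g^{k-1}]\leq C\varepsilon^2\int\zeta T+C_\varepsilon.$$
By positivity, $[P^i(\hat g^k-\tau^k)]\leq k[P^i(\hat g-\tau)\hat g^{k-1}]$. Therefore
\begin{equation}\label{eq:step1}
\int\zeta T\leq\int\zeta[P^i\tau^k]+C\varepsilon^2\int\zeta T+C_\varepsilon.
\end{equation}
For $k=0$ this is trivial.

\emph{Step 2: the Gauss--Bonnet theorem.} The level sets $N$ of $f$ have dimension $2i$. Let $J$ be the Jacobian of $f$, so that $|J-1|\leq C\varepsilon^2$. By \eqref{eq:slice}, \eqref{eq:Gauss} and \eqref{eq:absorb},
\begin{equation}\label{eq:step2}
\big|[P^i\tau^k]-k!\,J\,[R_N^i]_N\big|\leq C\varepsilon^2T+O(\LL),
\end{equation}
where $[\cdot]_N$ is the bracket on $TN$. The coarea formula gives
$$\int\zeta J\,[R_N^i]_N=\int\alpha(z)\int_1^2|\beta'(t)|\int_{N(z,t)}[R_N^i]_N\;dt\,dz.$$
By Chern's theorem \cite{Chern45}, the innermost integral is $i!\,(2\pi)^i\chi(N(z,t))$ plus a boundary integral. The boundary integrand is a universal linear combination of the brackets of $R_N^a\,\mathrm{II}^{2i-1-2a}$, where $\mathrm{II}$ is the second fundamental form of $\partial N(z,t)$ in $N$.

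The Euler characteristic is bounded by Lemma \ref{lem:Betti}. By Lemma \ref{lem:strainer}(d), $\mathrm{II}$ is the restriction of a combination of $\hat\nabla^2y$ and the $F_a$ with bounded coefficients. So the boundary integrand has order at most $2i-1$ and is $O(\LL)$. By the coarea formula for $(f,y)$, whose Jacobian is bounded, its total contribution is at most $C_\varepsilon$. Hence $\int\zeta J[R_N^i]_N\leq C_\varepsilon$.

Together with \eqref{eq:step1} and \eqref{eq:step2}, this gives $\int\zeta T\leq C\varepsilon^2\int\zeta T+C_\varepsilon$. Fix $\varepsilon=\varepsilon(n)$ with $C\varepsilon^2\leq\frac12$. Then $\int\zeta T$ is bounded in terms of $n$. Since $H\geq\varepsilon(\nabla^2\varphi+g)$, the density $T$ is at least a positive multiple of $D_{2i}(\nabla^2\varphi+g)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We use induction on $d$. The case $d=0$ is Bishop's inequality. Write $H=\nabla^2\varphi+g$.

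Let $d=2i+1$ be odd. Put $\hat g=g+d\varphi\otimes d\varphi$ and $P=K+H^2/2W$. Let $\zeta\geq0$ be a cut-off with $|\nabla\zeta|\leq3$, equal to $1$ on $B(p,1)$ and supported in $B(p,\frac32)$. Apply \eqref{eq:div} in the metric $\hat g$ to $\varphi$ and $\Theta=\zeta\hat g^{n-d}$. By \eqref{eq:graph}, the left-hand integrand is $\zeta[P^iH\hat g^{n-d}]/W$ up to terms of order at most $2i$. The right-hand integrand has order at most $2i$. As $[P^iH\hat g^{n-d}]$ is at least a positive multiple of $D_d(H)$, the claim follows from the induction hypothesis.

Let $d=2i\geq2$ be even, $k=n-d$ and $\mu=D_d(H)\,d\vol$. Put
$$\Lambda:=\sup\big\{r^{-k}\mu(B(x,r)):\ d_p(x)+4r\leq\tfrac32\big\}.$$
This is finite by smoothness, and $\mu(B(p,1))\leq C\Lambda$ by covering. Suppose that $\Lambda_l\to\infty$ along a sequence of data. Choose balls $B(x_l,r_l)$ realising at least half of the supremum, and rescale them to unit size. In the rescaled manifolds, the measures $\nu_l=r_l^{-k}\mu_l$ satisfy
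\begin{equation}\label{eq:picking}
\nu_l(B(x_l,1))\geq\tfrac12\Lambda_l,\qquad\nu_l(B(x',s))\leq\Lambda_ls^k\quad\text{for }x'\in B(x_l,2),\ s\leq\tfrac12.
\end{equation}
After passing to a subsequence, the rescaled manifolds converge to a pointed Alexandrov space $(X,x)$.

Call $x'\in\bar B(x,1)$ \emph{good} if $\nu_l(B(x_l',s))$ stays bounded for some $s>0$ and some $x_l'\to x'$. If the tangent cone at $x'$ splits off $\R^k$, then $x'$ is good. Indeed, for a small fixed $s$ and all large $l$, Lemma \ref{lem:local} applies at $x_l'$ after rescaling by $1/s$, and \eqref{eq:scaling} bounds $\nu_l(B(x_l',s/5))$.

The remaining points form a compact set $Z$. It is empty if $k=0$, and it has zero $k$-dimensional Hausdorff measure by (F1) if $k\geq1$. Cover $Z$ by finitely many open balls of radii $s_\beta\leq\frac14$ with $\sum(2s_\beta)^k\leq\frac14$. Cover the rest of $\bar B(x,1)$ by finitely many small balls around good points. For large $l$, \eqref{eq:picking} gives $\frac12\Lambda_l\leq\frac14\Lambda_l+O(1)$, a contradiction.
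\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Since $R=K-\frac12g^2$, Lemma \ref{lem:dom} gives $|R^j|\leq CD_{2j}(g)$. Apply Proposition \ref{prop:main} with $\varphi=0$ to the metric $r^{-2}g$, and use \eqref{eq:scaling}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
A manifold with $\sec\geq-1$ and diameter at most $D$ is covered by $C(n,D)$ unit balls. So Theorem \ref{thm:bound} and Lemma \ref{lem:examples} give (A) for $k=n-2$ and $k=n-4$, and for all $k<n$ under a lower bound on the curvature operator. For $n\leq6$, the only other non-zero intrinsic volumes are the volume and the Euler characteristic.

If the limit has dimension $m$, then for each small $r$ and all large $l$, $M_l$ is covered by $O(r^{-m})$ balls of radius $r$. Hence, for $M_l\in\MM^n_j$ and $0\leq a\leq j$,
\begin{equation}\label{eq:vanish}
\int_{M_l}|R^a|\longrightarrow0\qquad\text{if }n-2a>m.
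\end{equation}
This gives the last claim.
\end{proof}

\subsection{Collapse}
Let $M_l\to B$ be as in Theorem \ref{thm:collapse}. If $B$ is a point, the theorem follows from \eqref{eq:vanish} and the Gauss--Bonnet theorem, so we assume $m\geq1$. Constants may now depend on $B$. We first show that the Hessian in Lemma \ref{lem:maps} does not contribute in the limit.

\begin{Lemma}\label{lem:Hessians}
Let $u_l,w_l$ be as in Lemma \ref{lem:maps} for a fixed $\eta$. Let $e\geq1$ and $2a+e\leq2j$, and let $\Theta$ be a product of $n-2a-e$ factors, each equal to $g$ or $u^*g_B$. Then
$$\int_{M_l}[R^a(\nabla^2w)^e\,\Theta]\longrightarrow0.$$
\end{Lemma}
\begin{proof}
For a suitable fixed $\lambda$, the form $H=\nabla^2w+\lambda g$ is non-negative and dominates the components of $E$. By Proposition \ref{prop:main}, all products of order at most $2j$ formed from $K$ and forms dominated by a multiple of $H+g$ have bounded $L^1$-norm.

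For $s\in[0,1]$, let $\hat g=g+s\,dw\otimes dw$, and let $\hat\Theta$ arise from $\Theta$ by replacing $g$ with $\hat g$. Apply \eqref{eq:div} and \eqref{eq:Bochner} in this metric to $w$ and $\hat\Theta$. The derivative of $\hat\Theta$ is linear in $\hat\nabla du$ and so has order one. Every term other than $[\hat R^iF\hat\Theta]$ and $[\hat R^{i-1}F^2\hat\Theta]$ contains a factor $dw$, which tends to zero uniformly. Moreover, $W\to1$ and $\hat g-g\to0$ uniformly. By \eqref{eq:graph}, we conclude that
$$\int\Big[\big(R+\tfrac s2(\nabla^2w)^2\big)^i\,\nabla^2w\;\Theta\Big]\to0,\qquad\int\Big[\big(R+\tfrac s2(\nabla^2w)^2\big)^{i-1}(\nabla^2w)^2\,\Theta\Big]\to0,$$
for $2i+1\leq2j$ and $2\leq2i\leq2j$, respectively, and for $\Theta$ of the complementary degree. These are polynomials in $s$ of bounded degree, so their coefficients tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
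Let $\theta$ be a smooth double form on $B$ of bi-degree $(p,p)$. For $0\leq a\leq j$ and $b=n-2a-p\geq0$, put
$$I_l(a,b,\theta):=\frac1{a!}\int_{M_l}[R^a\,\bar g^b\,u^*\theta].$$
By Theorem \ref{thm:bound} and Lemma \ref{lem:lifts}, a different choice of the admissible maps $u$ changes this by $o(1)$. Put $q=(n-m)/2$. We claim that
\begin{equation}\label{eq:claim}
I_l(a,b,\theta)=\begin{cases}\dfrac{(2\pi)^q\chi(F_l)}{(a-q)!}\displaystyle\int_B[R_B^{\,a-q}\theta]+o(1)&\text{if $b=0$, $q\in\mathbb{Z}$ and $p\leq m$},\\[2mm] o(1)&\text{otherwise.}\end{cases}
\end{equation}
We use induction on $a$. The case $p>m$ is trivial, as then $\theta=0$. Take $u$ and $w$ from Lemma \ref{lem:maps} for some $\eta\leq1$. It suffices to prove \eqref{eq:claim} up to an error $O(\eta)$, since $\eta$ is arbitrary.

\emph{Step 1: the terms containing $E$.} Let $E_1,\ldots,E_e$ be components of $E$, where $e\geq1$ and $2a'+e\leq2a$. We show that
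\begin{equation}\label{eq:Esmall}
\limsup_{l\to\infty}\int_{M_l}|R^{a'}E_1\cdots E_e|\leq C\eta,
\end{equation}
with $C$ independent of $\eta$. By Lemma \ref{lem:dom}, the integrand is at most
$$C\sum_{c\leq a'}\big[K^c(\nabla^2w+\eta g+C_\eta\bar g)^e\,g^{n-2c-e}\big].$$
Expand this sum and integrate. The terms containing $\nabla^2w$ tend to zero by Lemma \ref{lem:Hessians}. Among the others, those containing $\bar g$ tend to zero by the induction hypothesis, because $c<a$ and $g=\bar g+u^*g_B$. What remains is $C\eta^e\sum_c\int[K^cg^{n-2c}]\leq C\eta$.

\emph{Step 2: the case $p=m$.} If $b\geq1$, then $n-2a>m$, and \eqref{eq:claim} follows from \eqref{eq:vanish}. If $b=0$, then $a=q$. Let $J=1+o(1)$ be the Jacobian of $u$ and $N$ the fibre of $u$ through a given point. By \eqref{eq:slice},
$$[R^au^*\theta]=([\theta]\circ u)\,J^2\,[R^a]_N.$$
The difference between $R_N$ and the restriction of $R$ is quadratic in $E$ with bounded coefficients. So \eqref{eq:Esmall} allows us to replace $R$ by $R_N$, and Theorem \ref{thm:bound} allows us to replace $J^2$ by $J$. The coarea formula and the Gauss--Bonnet theorem on the fibres give \eqref{eq:claim}.

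\emph{Step 3: the case $p<m$.} If $a=0$, then $b>n-m$, so that $\bar g^b=o(1)$ and \eqref{eq:claim} holds. Let $a\geq1$. The coordinate functions $z^\nu$ of the embedding $B\subset\R^N$ satisfy
\begin{equation}\label{eq:Nash}
\sum_\nu dz^\nu\otimes dz^\nu=g_B,\qquad\sum_\nu(1\otimes dz^\nu)\nabla^2z^\nu=0,\qquad\sum_\nu(\nabla^2z^\nu)^2=2R_B.
\end{equation}
Apply \eqref{eq:Bochner} with $i=a$ to $f^\nu=z^\nu\circ u$ and $\Theta=\bar g^bu^*\theta$, and sum over $\nu$.

On the left, $\sum|\nabla f^\nu|^2=m+o(1)$. Up to $o(1)$, the operator $\sum v_\nu\iota_\nu$ is the derivation induced by the horizontal projection in the second factor. It therefore maps $\bar g$ to $o(1)$ and $u^*\theta$ to $p\,u^*\theta+o(1)$. So the left-hand side is $(m-p)\,a!\,I_l(a,b,\theta)+o(1)$.

On the right, $\nabla^2f^\nu=u^*\nabla^2z^\nu+dz^\nu(E)$. Also, $D\Theta$ is the sum of a bounded form and of components of $E$ multiplied by bounded forms, with bounds independent of $\eta$. By \eqref{eq:Esmall}, all terms containing $E$ contribute $O(\eta)+o(1)$. The other terms are evaluated by \eqref{eq:Nash}. We arrive at
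$$(m-p)\,I_l(a,b,\theta)=2\,I_l(a-1,b,R_B\theta)+O(\eta)+o(1).$$
If $b=0$ and $q$ is an integer, then $m-p=2(a-q)$. In all cases, \eqref{eq:claim} follows from the induction hypothesis. This proves the claim.

Finally, insert $g=\bar g+u^*g_B$ into \eqref{eq:LK}. By \eqref{eq:claim}, only the term without $\bar g$ survives:
$$\int_{M_l}h\circ u\;d\Phi_k(M_l,\cdot)=\frac{I_l(j,0,h\,g_B^k)}{(2\pi)^j\,k!}+o(1)=\chi(F_l)\int_Bh\;d\Phi_k(B,\cdot)+o(1).$$
If $n-m$ is odd, the last equality holds because $\chi(F_l)=0$. By Theorem \ref{thm:bound}, we may replace $h\circ u$ with $h\circ\pi_l$.

Taking $h=1$ gives (B) for $k=n-2j$, and the same computation with $a=0$ gives it for $k=n$. For $k=0$, (B) is the multiplicativity of the Euler characteristic. For odd $n-k$, both $V_k(M_l)$ and $\chi(F_l)V_k(B)$ vanish. With Lemma \ref{lem:examples}, this covers all the cases of Corollary \ref{cor:A}.
\end{proof}

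\end{document}
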